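\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=14cm,totalheight=21.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}

\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2.}\par\nobreak\smallskip}
\newcommand{\head}[1]{\par\medskip\noindent\textit{#1.}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\hpq}{\hyp^{p,q}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\D}{\mathcal{D}}
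\newcommand{\F}{\mathcal{F}}
\newcommand{\Spin}{\mathrm{Spin}_0}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Euler characteristic and deformations in $\hpq$]{On the Euler characteristic and the deformations of $\hpq$-convex cocompact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $N$ be a closed aspherical manifold of dimension $p=2m$ whose fundamental group is $\hpq$-convex cocompact for some $q$. We prove that $(-1)^m\chi(N)>0$. This settles the strict form of Hopf's sign conjecture for this class, in every dimension and codimension. The proof applies a Bochner formula for spinor-valued forms to an invariant maximal submanifold, and then to its horospheres.

The same formula shows that several real forms of $\mathrm F_4$, $\mathrm E_6$, $\mathrm E_7$ and $\mathrm E_8$ have non-rigid higher higher Teichm\"uller spaces.
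\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\V$ be a real vector space with a symmetric bilinear form of signature $(p,q+1)$, where $p\ge2$ and $q\ge1$. The \emph{pseudo-hyperbolic space} is the quadric
\[\hpq:=\{x\in\V\ |\ \scal xx=-1\}.\]
A representation of a group $\Gamma$ in $\mathrm{PO}(p,q+1)$ is \emph{$\hpq$-convex cocompact} if $\Gamma$ acts properly discontinuously and cocompactly on a closed properly convex subset of $\hpq/\pm1$ which has non-empty interior and no segment in its ideal boundary \cite{DGK18}.

We consider the case where $\Gamma$ is the fundamental group of a closed aspherical manifold of dimension $p$. Such representations fill whole connected components of the representation variety \cite{BK23}, and each of them preserves a complete maximal spacelike $p$-submanifold \cite{SST23}. Examples include hyperbolic manifolds and Gromov--Thurston manifolds \cite{MST23}.

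\subsection{Main results}
Hopf conjectured that a closed negatively curved manifold of dimension $2m$ satisfies $(-1)^m\chi>0$. Our main theorem gives this conclusion with convex cocompactness in place of negative curvature.

\begin{thmx}\label{thm:euler}
Let $N$ be a closed aspherical manifold of dimension $p=2m$. If $\pi_1(N)$ has an $\hpq$-convex cocompact representation for some $q$, then
\[(-1)^m\chi(N)>0.\]
\end{thmx}

\begin{rem}
The difficulty is to exclude $\chi(N)=0$, and a cocompact action on a maximal submanifold is not enough for this. Indeed, the pseudo-flats of \cite{MT24} are complete maximal submanifolds which cover tori.
\end{rem}

\head{Exceptional Lie groups} A \emph{higher higher Teichm\"uller space} is a connected component of $\mathrm{Hom}(\pi_1(N),G)$ made of discrete and faithful representations, where $\dim N\ge3$ and $G$ is semisimple of higher rank. The problem of finding them is raised in \cite{Wie18}.

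Let $G$ be the connected adjoint group with Lie algebra $\mathfrak g$, and $H$ the connected subgroup with Lie algebra $\mathfrak h$, for one of the following rows.
\[\begin{array}{lll@{\qquad\quad}lll}
\mathfrak g&\mathfrak h&p&\mathfrak g&\mathfrak h&p\\ \hline
\mathfrak f_{4(4)}&\so(5,4)&4,5&\mathfrak e_{8(8)}&\so(8,8)&8\\
\mathfrak e_{6(2)}&\so(6,4)\oplus\mathfrak u(1)&4,6&\mathfrak e_{8(-24)}&\so(12,4)&4,12\\
\mathfrak e_{6(-14)}&\so(8,2)\oplus\mathfrak u(1)&8&\so^*(10)&\so(6,2)\oplus\mathfrak u(1)&6\\
\mathfrak e_{7(-5)}&\so(8,4)\oplus\mathfrak{su}(2)&4,8&\mathfrak{su}(2,2+l)&\so(4,2)\oplus\mathfrak u(l)&4
\end{array}\]
Writing the non-compact factor of $\mathfrak h$ as $\so(p,q+1)$ gives a projection $H\to\mathrm{PO}(p,q+1)$.

\begin{thmx}\label{thm:exc}
Let $(G,H,p)$ be as above and let $N$ be a closed aspherical $p$-manifold. Let $\mathcal T\subset\mathrm{Hom}(\pi_1(N),H)$ be the set of representations whose projection is $\hpq$-convex cocompact. Then the $G$-conjugates of the elements of $\mathcal T$ form a union of connected components of $\mathrm{Hom}(\pi_1(N),G)$, and they are all discrete and faithful.
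\end{thmx}

These components are non-empty and non-rigid for many $N$ (Remark~\ref{rem:bend}). They contain no representation which is Zariski dense in $G$. In this they resemble maximal representations of surface groups in Hermitian groups which are not of tube type.

\subsection{Historical background}
\head{Sign of the Euler characteristic} Hopf's conjecture holds in dimension $4$, where the Gauss--Bonnet integrand is positive \cite{Che55}. From dimension $6$ on, the sectional curvature does not control the sign of the integrand \cite{Ger76}. Gromov proved the strict inequality for K\"ahler hyperbolic manifolds \cite{Gro91}.

More is known about the weak inequality $(-1)^m\chi\ge0$. It follows from \cite{AOS24} for Gromov--Thurston branched covers, and from the preprint \cite{OAI26} for all closed aspherical $4$-manifolds. The earlier work closest to ours in method is by Tamburelli \cite{Tam26}. He proves $\chi\ge0$ for convex projective $4$-manifolds through a Bochner identity with flat coefficients.

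For $q=1$, Theorem~\ref{thm:euler} can be read off a smooth convex Cauchy hypersurface, whose curvature operator is diagonal and negative. To our knowledge it was open for every even $p\ge4$ and every $q\ge2$.

\head{Components of discrete and faithful representations} Non-rigid higher higher Teichm\"uller spaces were found by Benoist in $\mathrm{PGL}(p+1,\R)$ \cite{Ben05}, by Barbot in $\mathrm{PO}(p,2)$ \cite{Bar15}, and by Beyrer and Kassel in $\mathrm{PO}(p,q+1)$ \cite{BK23}. We know of no earlier one in an exceptional group. Theorem~\ref{thm:exc} combines \cite{BK23} with a rigidity statement in the spirit of \cite{GM87}. At a Fuchsian representation, the vanishing theorem that we need goes back to \cite{MM63,Rag65}. We need it at every point of $\mathcal T$, where the image is in general not a lattice.

\subsection{Main ingredients}
Our Bochner formula is in the spirit of that of Moriani and Trebeschi \cite{MT24}. They reverse the sign of the metric on the normal bundle, regard the second fundamental form as a $1$-form with values in a Riemannian bundle, and obtain a Bochner formula in which the codimension plays no role.

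We let the same $1$-form act on the spinors of $\V$, where it is the self-adjoint part of a flat connection. The Hodge Laplacian of this connection is at least $(k-p/2)^2$ on $k$-forms, for every $q$ (Proposition~\ref{pro:bochner}). The computation uses the action of $\mathfrak{sl}_2$ on spinor-valued forms \cite{Slu96}, and Gromov's idea of a Lefschetz operator with a bounded primitive \cite{Gro91}.

\head{Horospheres} If $\chi(N)=0$, this Laplacian is invertible on the maximal submanifold. To reach a contradiction we use the Bochner formula a second time. Each horosphere is a spacelike submanifold of a flat space, and it follows that its \emph{helicity}, a twisted version of $\int\alpha\wedge d\alpha$, is bounded from below (Proposition~\ref{pro:helicity}). Invertibility then bounds the helicity from above as well. As a result, two forms with distant supports have a very small linking number. But convex cocompactness produces exponentially distant forms with linking number one.

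\subsection{Organization of the paper}
Section~\ref{sec:geometry} collects the geometric background. Section~\ref{sec:bochner} contains the Bochner formula, which is applied to horospheres in Section~\ref{sec:horo}. Theorem~\ref{thm:euler} is proved in Section~\ref{sec:euler}, and Theorem~\ref{thm:exc} in Section~\ref{sec:exc}.

\section{Pseudo-hyperbolic geometry}\label{sec:geometry}
Let $N$ be a closed aspherical $p$-manifold, with an $\hpq$-convex cocompact representation of $\Gamma=\pi_1(N)$. The representation is faithful, since $\Gamma$ is torsion-free. The letters $C$ and $a$ denote positive constants which may change from line to line.

Fix an orthogonal splitting $x=(x_+,x_-)$ of $\V$ into a positive and a negative subspace. It defines a Euclidean norm $\|\cdot\|$, singular values $\sigma_1\ge\sigma_2\ge\dots$, and a map
\[\pi(x):=x_+/\|x_-\|\in\R^p.\]

\subsection{The invariant submanifold}
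We use the following two results.

\begin{thm}[\cite{DGK18,DGK24}, with \cite{BPS19}]\label{thm:anosov}
The group $\Gamma$ is word hyperbolic and the representation is $P_1$-Anosov. Its limit set is homeomorphic to $\partial\Gamma$, and lifts to a set $\Lambda$ of isotropic rays with $\scal\xi\eta<0$ for distinct rays. Moreover,
\[\sigma_2(\gamma)/\sigma_1(\gamma)\le Ce^{-a|\gamma|},\]
where $|\gamma|$ is the word length. Every limit of $\gamma/\sigma_1(\gamma)$ as $\gamma\to\infty$ has the form $\pm\scal\cdot\eta\,\xi$, where $\xi$ and $\eta$ span rays of $\Lambda$.
\end{thm}

The sign condition makes $\pi\colon\Lambda\to\mathbb S^{p-1}$ injective. It is surjective because $\check H^{p-1}(\partial\Gamma)\ne0$ \cite{BM91}. Hence $\partial\Gamma$ is a $(p-1)$-sphere, and the next result applies.

\begin{thm}[{\cite[Corollary 1.1 and Sections 3--4]{SST23}}]\label{thm:sst}
The group $\Gamma$ acts properly discontinuously and cocompactly on a complete maximal spacelike $p$-submanifold $M\subset\hpq$ with boundary $\Lambda$. One has $\scal x{x'}\le-1$ on $M$. The map $\pi$ is a diffeomorphism from $M$ to the open unit ball, and a homeomorphism from $M\cup\Lambda$ to the closed one.
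\end{thm}

Here $M$ is lifted to the quadric, and $\Gamma$ to the subgroup of $\mathrm O(\V)$ preserving this lift. The quotient $M/\Gamma$ is homotopy equivalent to $N$. Let $\Spin(\V)$ be the identity component of the spin group. The preimage of $\Gamma$ in it is finitely generated and linear, hence virtually torsion-free by Selberg's lemma. After passing to a finite cover of $N$, we may therefore assume that $\Gamma\subset\Spin(\V)$. We fix a point $o\in M$.

\begin{lem}\label{lem:contract}
For $x\in M$ we have $d(o,x)\le C(1+\log\|x\|)$. The differential of $\pi|_M$ at $x$ has norm at most $C\|x\|^{-a}$ for the induced metric of $M$.
\end{lem}
\begin{proof}
We first claim that $\scal x\xi<0$ for $x\in M$ and $\xi\in\Lambda$. The function $\scal\cdot\xi$ is non-positive on $M$. At a zero it would be critical, so that $\xi$ would be an isotropic vector of the negative definite normal space. This proves the claim.

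Write $x=\gamma x_0$ with $x_0$ in a fixed compact subset of $M$. By the claim and Theorem~\ref{thm:anosov}, $\|x\|$ is comparable to $\sigma_1(\gamma)$. Since $\sigma_2\ge1$, we get
\[C^{-1}e^{a|\gamma|}\le\|x\|\le Ce^{C|\gamma|}.\]
The first assertion follows, because $d(o,x)\le C(1+|\gamma|)$. Since $\pi$ is homogeneous of degree zero, a unit vector $u\in\T_{x_0}M$ satisfies
\[|d\pi(\gamma u)|\le C\,\frac{\|\gamma x_0\wedge\gamma u\|}{\|\gamma x_0\|^2}\le C\,\frac{\sigma_2(\gamma)}{\sigma_1(\gamma)},\]
which gives the second.
\end{proof}

\subsection{Horospheres}\label{sub:horo}
Fix a vector $w$ spanning a ray of $\Lambda$. For $x\in M$ and $t\in\R$ set
\[b(x):=\log(-\scal xw),\qquad \Sigma_t:=\{b=t\},\qquad w_t:=e^{-t}w.\]
On the \emph{horosphere} $\Sigma_t$ we have $\scal x{w_t}=-1$. The gradient of $b$ is minus the tangential part of $w_t$, which is not zero. So $\Sigma_t$ is a complete hypersurface of $M$.

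The gradient and the Hessian of $b$ depend continuously and equivariantly on $(x,\R_+w)\in M\times\Lambda$, and $\Gamma$ acts cocompactly on $M\times\Lambda$. Hence $|\nabla b|^{\pm1}$ and $|\nabla^2b|$ are bounded. The flow of $\nabla b/|\nabla b|^2$ thus identifies the \emph{collar} $\{|b-t|\le1\}$ with $\Sigma_t\times[-1,1]$, with a bi-Lipschitz constant independent of $t$. In particular, for all $x\in M$ and $r>0$,
\begin{equation}\label{eq:volume}
\vol\big(\Sigma_t\cap B(x,r)\big)\le C\,\vol\big(B(x,r+C)\big)\le Ce^{Cr}.
\end{equation}

\section{Spinor-valued forms and Bochner formula}\label{sec:bochner}
In this section $\V$ has any signature $(n,r)$, and $x\colon M\to\V$ is any spacelike immersion of an $n$-manifold. We write $\sff$ for its second fundamental form \emph{in $\V$}, and $(e_i)$ for a local orthonormal frame of $\T M$. Braces denote anticommutators.

\subsection{Metrics on spinors}
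Let $S\ne0$ be a finite-dimensional complex Clifford module, with $\{c(u),c(v)\}=2\scal uv$. Let $T$ be a positive definite $n$-plane in $\V$. Take an orthonormal basis adapted to $T\oplus T^\perp$, and average a Hermitian metric over the finite group that it generates in the Clifford algebra. We get a metric $h_T$ on $S$ for which $c(v)$ is self-adjoint when $v\in T$, and skew-adjoint when $v\in T^\perp$.

The stabilizer of $T$ in $\Spin(\V)$ is connected and its Lie algebra acts by skew-adjoint maps. So we can, and do, choose the family $T\mapsto h_T$ to be $\Spin(\V)$-equivariant. Along a path $T_t$ with orthonormal basis $(f_j)$,
\begin{equation}\label{eq:variation}
\dot h=-2h(\psi\,\cdot,\cdot),\qquad\psi:=\tfrac12\sum_jc(\dot f_j^{\,\perp})\,c(f_j).
\end{equation}
Indeed, if $T_t=g_tT_0$, the formula holds with $\psi$ the self-adjoint part of $\dot gg^{-1}$. This is its component in the span of $c(T^\perp)c(T)$, which is determined by $[\psi,c(f_j)]=c(\dot f_j^{\,\perp})$.

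Along $M$, we accordingly define a $1$-form with values in $\mathrm{End}(S)$ by
\[\psi(u):=\tfrac12\sum_jc\big(\sff(u,e_j)\big)\,c(e_j).\]
Let $\partial$ be the trivial connection on $M\times S$.

\begin{de}\label{de:admissible}
A Hermitian metric on $M\times S$ is \emph{admissible} if it is parallel for $\nabla:=\partial-\psi$, and if $c(v)$ is self-adjoint for tangent $v$ and skew-adjoint for normal $v$.
\end{de}

By \eqref{eq:variation}, the metric $h_x:=h_{\T_xM}$ is admissible.

\subsection{The Lefschetz operator}
Fix an admissible metric, and extend $\nabla$ to $S$-valued forms using the Levi-Civita connection. Let $\varepsilon_i$ be the exterior product by the dual of $e_i$, and $\iota_i$ its adjoint. We let $\V$ act on forms by
\[c(v)(\varphi\otimes s):=(-1)^{\deg\varphi}\varphi\otimes c(v)s,\]
so that $c(v)$ anticommutes with all $\varepsilon_i$ and $\iota_i$. Put
\[c_i:=c(e_i),\qquad a_{ij}:=c\big(\sff(e_i,e_j)\big),\qquad\psi_i:=\psi(e_i),\qquad X:=c(x).\]
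The exterior derivative of the trivial connection and its formal adjoint are
\[d=\sum_i\varepsilon_i(\nabla_{e_i}+\psi_i),\qquad d^*=-\sum_i\iota_i(\nabla_{e_i}-\psi_i).\]
The equations of Gauss, Codazzi and Ricci will enter only through $d^2=0$. We set $\Delta:=\{d,d^*\}$, and define the \emph{Lefschetz operator} by
\[L:=\{d,X\}=\sum_i\varepsilon_ic_i,\qquad\text{with adjoint}\quad L^*=\sum_ic_i\iota_i.\]
The Clifford relations give $[\psi_i,c_j]=a_{ij}$. Hence $[\nabla_u,c(v)]=c(\nabla_uv)$ for tangent fields $v$, and $L$ is parallel. On $k$-forms we also have
\begin{equation}\label{eq:sl2}
[L,d]=0,\qquad[L,\iota_i]=-c_i,\qquad[L,L^*]=2\sum_i\varepsilon_i\iota_i-\sum_ic_i^2=2k-n.
\end{equation}

\subsection{The Bochner formula}
\begin{pro}\label{pro:bochner}
The operator $\D:=[L,d^*]$ is formally skew-adjoint, and
\[\D=[L^*,d],\qquad\Delta=\D^*\D.\]
If moreover $\scal xx=-1$ on $M$, then on $k$-forms
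\[\Delta=\D_0^*\D_0+\left(k-\tfrac n2\right)^2,\qquad\text{where}\quad\D_0:=\D-\left(k-\tfrac n2\right)X.\]
\end{pro}
\begin{proof}
Since $L$ is parallel, \eqref{eq:sl2} gives
\[\D=\sum_ic_i\nabla_{e_i}-\sum_ic_i\psi_i-\sum_{i,j}\iota_i\varepsilon_ja_{ij}.\]
By the symmetry of $\sff$ we have $\sum_ic_i\psi_i=-\frac12\sum_ia_{ii}$. Therefore
\begin{equation}\label{eq:D}
\D=\sum_ic_i\nabla_{e_i}+\sum_{i,j}a_{ij}\left(\varepsilon_i\iota_j-\tfrac12\delta_{ij}\right).
\end{equation}
The first sum is skew-adjoint because the $c_i$ are self-adjoint. The second is skew-adjoint because $a_{ij}=a_{ji}$ is skew-adjoint and commutes with $\varepsilon_i\iota_j$. Taking adjoints in the definition of $\D$ now gives $\D=[L^*,d]$.

By the Jacobi identity and \eqref{eq:sl2}, $[L,\D]=[[L,L^*],d]=2d$. Since $(d^*)^2=0$, we have $\{d^*,\D\}=0$. The commutator of $L$ with this identity reads $2\D^2+2\Delta=0$, which proves the first part.

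Assume now that $\scal xx=-1$. Then $x$ is normal and $\scal{\sff(e_i,e_j)}x=-\delta_{ij}$. Thus $X$ is skew-adjoint, $X^2=-1$, and $\{a_{ij},X\}=-2\delta_{ij}$. It follows that $[\psi_i,X]=c_i$, so $X$ is parallel. Equation~\eqref{eq:D} then gives $\{\D,X\}=n-2k$. Hence $\D_0$ is skew-adjoint and anticommutes with $X$, and it remains to expand $-\D^2$.
\end{proof}

\subsection{Two consequences}
The first one concerns closed quotients.

\begin{cor}\label{cor:vanishing}
Let $\Gamma\subset\Spin(\V)$ be as in Section~\ref{sec:geometry}, and let $U$ be a finite-dimensional unitary representation of $\Gamma$. Then $H^k(\Gamma;S\otimes U)=0$ for $k\ne p/2$.
\end{cor}
\begin{proof}
The product metric on the Clifford module $S\otimes U$ is admissible and $\Gamma$-invariant. By Proposition~\ref{pro:bochner}, the closed aspherical manifold $M/\Gamma$ has no non-zero harmonic $k$-form with values in the associated flat bundle.
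\end{proof}

On a complete manifold, for any flat bundle with any Hermitian metric, the operator $d+d^*$ is essentially self-adjoint and has propagation speed one \cite{Che73}. In particular, compactly supported smooth forms are dense in $\mathrm{Dom}(d)\cap\mathrm{Dom}(d^*)$. For forms, $(\cdot,\cdot)$ and $\|\cdot\|$ denote the $L^2$ product and norm. Let $P$ be the orthogonal projection onto $\ker d^*$. Its kernel is the closure of the differentials of compactly supported forms.

\begin{cor}\label{cor:primitive}
Assume that $M$ is complete of dimension $n=2m-1$. Every square integrable $(m-1)$-form $\mu$ satisfies
\[\|L^*P\mu\|\le\|PL\mu\|.\]
\end{cor}
\begin{proof}
The operator $L$ is bounded and commutes with $d$, so $PL=PLP$. We may thus assume $\mu=P\mu$. For a compactly supported $(m-1)$-form $\varphi$ we have $L^*d\varphi=\D\varphi+dL^*\varphi$, hence
\[|(L\mu,d\varphi)|=|(\mu,\D\varphi)|\le\|\mu\|\left(\|d\varphi\|^2+\|d^*\varphi\|^2\right)^{1/2}.\]
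By density, the inequality between the outer terms also holds for $P\varphi$, which is coclosed and has the same differential as $\varphi$. This shows that $\|(1-P)L\mu\|\le\|\mu\|$. On the other hand, \eqref{eq:sl2} gives $\|L\mu\|^2=\|L^*\mu\|^2+\|\mu\|^2$. The result follows by subtraction.
\end{proof}

\section{Bochner formula applied to horospheres}\label{sec:horo}
We return to the setting of Section~\ref{sec:geometry}, with $p=2m$. We fix a horosphere $\Sigma=\Sigma_t$, of dimension $n=2m-1$. In this section $(e_i)$ is a frame of $\Sigma$, and $d$, $L$ and $L^*$ act on forms on $\Sigma$.

\subsection{Horospheres in a flat space}
The space $\V':=w^\perp/\R w$ has signature $(n,q)$. Given $x_0\in\Sigma$, the map $x\mapsto x-x_0$ induces an isometric immersion of $\Sigma$ in $\V'$.

Put $W:=c(w_t)$. Along $\Sigma$ we have
\begin{equation}\label{eq:WX}
W^2=0,\qquad\{W,X\}=-2,\qquad\{d,W\}=0,\qquad[L,W]=[L,X]=0.
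\end{equation}
The first two relations show that the kernel and the image of $W$ in $S$ coincide. We call this subspace $S'$. It is a Clifford module for $\V'$.

The vector $e_0:=x-w_t$ has norm $1$, and is orthogonal to $x$ and to $\T_x\Sigma$. Along $\Sigma$ we equip $S$ with the metric
\[h'_x:=h_{T'_x},\qquad T'_x:=\R e_0\oplus\T_x\Sigma.\]
For this metric $X$ and $c(e_0)$ are unitary, so $W=X-c(e_0)$ has norm at most $2$. By cocompactness on $M\times\Lambda$, the metrics $h'$ and $h$ are comparable, uniformly in $x$ and $t$.

\begin{lem}\label{lem:admissible}
The restriction of $h'$ to $S'$ is admissible for the immersion $\Sigma\to\V'$.
\end{lem}
\begin{proof}
Every normal vector in $\V'$ has a representative orthogonal to $x$, $w$ and $\T_x\Sigma$, hence to $T'_x$. This gives the conditions on adjoints.

Let $\sff'$ be the second fundamental form of $\Sigma$ in $\V$. It takes values in $w^\perp$, and projects to the second fundamental form in $\V'$. For $u\in\T_x\Sigma$ we have $\partial_ue_0=u\in T'_x$. The component of $\partial_ue_j$ orthogonal to $T'_x$ is therefore $\sff'(u,e_j)+\scal u{e_j}e_0$. So the operator in \eqref{eq:variation} is
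\[\tfrac12\sum_{j=1}^nc\big(\sff'(u,e_j)\big)c(e_j)+\tfrac12c(e_0)c(u).\]
It remains to see that $c(e_0)S'$ is orthogonal to $S'$. On $S'$, the self-adjoint map $c(e_0)$ agrees with the skew-adjoint map $X$. Hence the form $h'(c(e_0)\,\cdot,\cdot)$ on $S'$ is both Hermitian and skew-Hermitian, and it vanishes.
\end{proof}

\subsection{Helicity}
Orient the positive $p$-planes $T$ continuously. For an oriented orthonormal basis $(f_j)$ of $T$, the map $\tau_T:=\mathrm i^m c(f_1)\cdots c(f_p)$ is an $h_T$-self-adjoint involution of $S$. It anticommutes with $c(T)$ and commutes with $c(T^\perp)$. Thus every $c(v)$ is skew-adjoint for the indefinite Hermitian form
\[\beta(s,s'):=h_T(\tau_Ts,s').\]
It follows that $\beta$ is $\Spin(\V)$-invariant, hence independent of $T$. Moreover, $S'=WS$ is isotropic for $\beta$.

Orient $\Sigma$ so that $(e_0,e_1,\dots,e_n)$ is an oriented basis of $T'_x$. For $S$-valued forms of complementary degrees, set
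\[B(\alpha,\alpha'):=\int_\Sigma\beta(\alpha\wedge\alpha')=(\alpha,J\alpha').\]
Here $J=\pm*\otimes\,\tau_{T'_x}$ is a pointwise isometry. Since $n$ is odd, our sign convention makes every $c(v)$ symmetric for $B$. For compactly supported $(m-1)$-forms, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
B(\alpha,d\alpha')=(-1)^mB(d\alpha,\alpha'),\qquad\text{that is,}\qquad Jd\alpha'=(-1)^md^*J\alpha'.
\end{equation}

Let $\mathcal E$ be the space of smooth $S$-valued $(m-1)$-forms $\alpha$ on $\Sigma$ with $\alpha$ and $d\alpha$ square integrable. By completeness, compactly supported forms are dense in $\mathcal E$ for the graph norm. By \eqref{eq:stokes}, the \emph{helicity}
\[\F(\alpha,\alpha'):=\pm\,\mathrm i^mB(\alpha,d\alpha')\]
is a Hermitian form on $\mathcal E$. Its sign is fixed by the next statement.

\begin{pro}\label{pro:helicity}
For one choice of the sign, there is a constant $C_0$ depending only on $p$ such that
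\[\F(\alpha,\alpha)\ge-C_0\|d\alpha\|^2\qquad\text{for all }\alpha\in\mathcal E.\]
\end{pro}
\begin{proof}
We may assume that $\alpha$ has compact support. Put
\[\omega:=d\alpha,\qquad\mu:=W\alpha,\qquad\nu:=WX\alpha.\]
The forms $\mu$ and $\nu$ take values in $S'$. By \eqref{eq:WX} and $\{d,X\}=L$,
\begin{equation}\label{eq:munu}
-2\alpha=\nu+X\mu,\qquad d\mu=-W\omega,\qquad d\nu+L\mu=WX\omega.
\end{equation}

\step{1}{The main term of the helicity}
Using \eqref{eq:stokes} and \eqref{eq:munu}, we compute
\[B(\nu,\omega)=B(X\alpha,W\omega)=-B(X\alpha,d\mu)=-(-1)^mB(L\alpha-X\omega,\mu).\]
Since $S'$ is isotropic, $B(L\nu,\mu)=0$, so $B(L\alpha,\mu)=-\frac12B(XL\mu,\mu)$. Therefore
\begin{equation}\label{eq:main}
-2B(\alpha,\omega)=\tfrac{(-1)^m}2B(XL\mu,\mu)+(-1)^mB(X\omega,\mu)+B(X\mu,\omega).
\end{equation}
Each of the last two terms is at most $\|\mu\|\|\omega\|$ in absolute value.

\step{2}{The main term is definite on primitive forms}
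We work at a point. Let $\mu_0$ be an $S'$-valued $(m-1)$-form with $L^*\mu_0=0$. By \eqref{eq:sl2} it is a lowest weight vector of weight $-1$, so $L^*L\mu_0=\mu_0$ and $L^2\mu_0=0$. Hence
\[L\mu_0=\exp\left(\tfrac\pi2(L-L^*)\right)\mu_0.\]
Now $L-L^*$ is the sum of the operators $(\varepsilon_i+\iota_i)c_i$, which commute and have square $-1$. The exponential is thus their product, which is $\pm*\otimes\,c_1\cdots c_n$. As $X=c(e_0)$ on $S'$, we obtain $XL\mu_0=\pm\,\mathrm i^{-m}(*\otimes\tau_{T'_x})\mu_0$, and so
\[\beta(XL\mu_0\wedge\mu_0)=\pm\,\mathrm i^{-m}|\mu_0|^2\,\vol,\]
with a sign which depends only on $m$.

The component of $\mu$ orthogonal to $\ker L^*$ has norm at most $C|L^*\mu|$, with $C$ depending only on $p$ by \eqref{eq:sl2}. For the right choice of sign in $\F$, Equation~\eqref{eq:main} therefore gives
\begin{equation}\label{eq:lower}
4\F(\alpha,\alpha)\ge\tfrac12\|\mu\|^2-C\|L^*\mu\|^2-4\|\mu\|\|\omega\|\ge-C\|L^*\mu\|^2-8\|\omega\|^2.
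\end{equation}

\step{3}{Choice of gauge}
Replace $\alpha$ by $\alpha+d\varphi$, with $\varphi$ compactly supported. This changes neither $\omega$ nor $\F(\alpha,\alpha)$, and it replaces $\mu$ by $\mu-d(W\varphi)$. Every compactly supported $S'$-valued form can be written $W\varphi$. Passing to the limit, \eqref{eq:lower} holds with $P\mu$ in place of $\mu$, where $P$ is the projection for $S'$-valued forms.

By Lemma~\ref{lem:admissible} we can apply Corollary~\ref{cor:primitive} to $\Sigma\to\V'$. Together with \eqref{eq:munu}, it gives
\[\|L^*P\mu\|\le\|PL\mu\|=\|P(WX\omega)\|\le2\|\omega\|.\qedhere\]
\end{proof}

\section{The Euler characteristic}\label{sec:euler}
We can now prove the main result.

\begin{thmA}
Let $N$ be a closed aspherical manifold of dimension $p=2m$. If $\pi_1(N)$ has an $\hpq$-convex cocompact representation for some $q$, then $(-1)^m\chi(N)>0$.
\end{thmA}
\begin{proof}
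The Euler characteristic is multiplicative under finite covers, so we may assume $\Gamma\subset\Spin(\V)$. We use the metric $h$ on $M$ and the metric $h'$ on the horospheres. All constants below are independent of $t$. By cocompactness $\psi$ is bounded on $M$, so
\begin{equation}\label{eq:growth}
h_x\le e^{Cd(x,x')}h_{x'}\qquad\text{for all }x,x'\in M.
\end{equation}

\step{1}{If the theorem fails, the Laplacian is invertible}
By Proposition~\ref{pro:bochner}, $\Delta\ge1$ on square integrable $S$-valued forms on $M$, in every degree other than $m$. Let $\mathcal H$ be its kernel in degree $m$. Atiyah's $L^2$-index theorem \cite{Ati76} equates the $\Gamma$-index of $d+d^*$ with its index on $M/\Gamma$. This gives
\[\dim_\Gamma\mathcal H=(-1)^m\chi(N)\dim S.\]
A non-zero Hilbert $\Gamma$-module has positive dimension, so it suffices to prove that $\mathcal H\ne0$.

Assume that $\mathcal H=0$. The non-zero spectra of $\Delta$ on even and on odd forms coincide. Hence $\Delta\ge1$ in degree $m$ as well.

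\step{2}{The helicity is bounded}
Let $\alpha\in\mathcal E$ have compact support in $\Sigma_t$, and put $\omega=d\alpha$. Let $\tilde\alpha$ and $\tilde\omega$ be their pullbacks to the collar of Subsection~\ref{sub:horo}. By \eqref{eq:growth}, $\|\tilde\omega\|\le C\|\omega\|$. Let $\rho$ be a fixed smooth function of $b-t$, equal to $1$ for $b\le t+\frac12$ and to $0$ for $b\ge t+1$.

The $m$-form $\zeta:=d\rho\wedge\tilde\alpha$ is smooth and compactly supported in $M$. Define smooth square integrable forms on $M$ by
\[\kappa:=d^*\Delta^{-1}\zeta,\qquad\eta:=-d^*d\Delta^{-1}\zeta.\]
They are coclosed, and $d\kappa=\zeta+\eta$. Since $\Delta\ge1$,
\[\|\eta\|\le\|d\eta\|=\|d\rho\wedge\tilde\omega\|\le C\|\omega\|.\]

On $\{b<t+\frac12\}$ we have $d\kappa=\eta$, so $\Delta\kappa=\Delta\eta=0$ there. Interior elliptic estimates are uniform on $M$. They bound the values of $\kappa$ and $\eta$ on $\Sigma_t$ by their $L^2$ norms on balls of a fixed small radius. Integrating over $\Sigma_t$ and using \eqref{eq:volume}, we find that
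\[\alpha_-:=\kappa|_{\Sigma_t}\qquad\text{and}\qquad\alpha_+:=\alpha-\alpha_-\]
belong to $\mathcal E$, with $\|d\alpha_\pm\|\le C\|\omega\|$.

The form $\alpha_-$ extends to $\{b\le t\}$ as $\kappa$, with differential $\eta_-:=\eta$. The form $\alpha_+$ extends to $\{b\ge t\}$ as $\rho\tilde\alpha-\kappa$, with differential $\eta_+:=\rho\tilde\omega-\eta$. All these forms are square integrable and $M$ is complete, so Stokes' theorem applies on each side of $\Sigma_t$:
\[|\F(\alpha_\pm,\alpha_\pm)|=\left|\int_{\{\pm(b-t)\ge0\}}\beta(\eta_\pm\wedge\eta_\pm)\right|\le C\|\omega\|^2.\]

By Proposition~\ref{pro:helicity}, the Hermitian form $\mathcal G:=\F+C_0(d\,\cdot,d\,\cdot)$ is positive semi-definite on $\mathcal E$. Hence
\[0\le\mathcal G(\alpha,\alpha)\le2\mathcal G(\alpha_+,\alpha_+)+2\mathcal G(\alpha_-,\alpha_-)\le C\|d\alpha\|^2.\]
The Cauchy--Schwarz inequality for $\mathcal G$ now gives, for compactly supported $\alpha$ and $\alpha'$,
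\begin{equation}\label{eq:bounded}
|(\alpha,Jd\alpha')|=|\F(\alpha,\alpha')|\le C_1\|d\alpha\|\,\|d\alpha'\|.
\end{equation}

\step{3}{Distant forms are almost unlinked}
In this step all operators act on $\Sigma_t$, and $D:=d+d^*$. Let $Z$ be the closure of the image of $d^*$ in degree $m-1$, and let $\alpha^Z$ be the orthogonal projection of $\alpha$ onto $Z$. Then $D\alpha^Z=d\alpha$. By \eqref{eq:stokes} the forms $Jd\alpha'$ are dense in $Z$, so \eqref{eq:bounded} says that $\|\alpha^Z\|\le C_1\|d\alpha\|$. By density, $D^2\ge C_1^{-2}$ on its invariant subspace $Z$.

Fix a smooth odd function $f$ with $f(\lambda)=1/\lambda$ for $|\lambda|\ge C_1^{-1}$. Then $\alpha^Z=f(D)d\alpha$. The function $f$ is square integrable and all its derivatives are integrable. So its Fourier transform is integrable and decreases rapidly at infinity. Following \cite{CGT82}, write
\[f(D)=\frac1{2\pi}\int_\R\hat f(s)\,e^{\mathrm isD}\,ds.\]
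Suppose that the supports of $d\alpha$ and $d\alpha'$ are at distance at least $R\ge1$ in $\Sigma_t$. By finite propagation speed, the range $|s|<R$ does not contribute to $(f(D)d\alpha,Jd\alpha')$. Therefore, for every $j\ge1$,
\begin{equation}\label{eq:decay}
|\F(\alpha,\alpha')|\le C(j)\,R^{-j}\,\|d\alpha\|\,\|d\alpha'\|.
\end{equation}

\step{4}{Two linked forms}
Split $\R^p=\R^m\times\R^m$ so that $\pi(w)$ lies in neither factor. Take an $m$-form of integral $1$ on $\R^m$, supported very close to $0$, and let $\theta_1,\theta_2$ be its pullbacks by the two projections. Both vanish near $\pi(w)$. Their supports meet only near the origin, and $\int\theta_1\wedge\theta_2=\pm1$. Choose primitives $\lambda_i$ of $\theta_i$ on $\R^p$ which vanish on an open neighbourhood $U$ of $\pi(w)$. Choose $s\in S$ with $\beta(s,s)=1$, and set
\[\alpha_i:=(\pi^*\lambda_i)|_{\Sigma_t}\otimes s.\]

The function $-\scal xw/\|x\|$ is continuous on $M\cup\Lambda$, and positive on the compact complement of $\pi^{-1}(U)$. Thus $e^b\le C\|x\|$ on $M$, and $\|x\|\le Ce^b$ on the supports of the forms $\pi^*\lambda_i$. In particular, these supports meet $\{b\le t\}$ in compact sets. For large $t$, Stokes' theorem gives
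\[|\F(\alpha_1,\alpha_2)|=\left|\int_{\{b\le t\}}\pi^*(\theta_1\wedge\theta_2)\right|=1.\]
By Lemma~\ref{lem:contract}, the supports of the $\alpha_i$ lie in $B(o,Ct)$, and $d\pi$ is bounded. Together with \eqref{eq:volume} and \eqref{eq:growth}, this yields
\[\|d\alpha_1\|\,\|d\alpha_2\|\le e^{C_2t}.\]

On $\Sigma_t$ we have $\|x\|\ge e^t/C$. So for large $t$ the set $\pi(\Sigma_t)$ is close to the unit sphere, where the supports of $\theta_1$ and $\theta_2$ are a fixed distance apart. By Lemma~\ref{lem:contract} we also have $|d\pi|\le Ce^{-at}$ on all of $\Sigma_t$. Hence the supports of $d\alpha_1$ and $d\alpha_2$ are at distance at least $e^{at}/C$ in $\Sigma_t$. Inequality~\eqref{eq:decay} becomes
\[1\le C(j)\,e^{(C_2-aj)t}.\]
For $j>C_2/a$ this fails as $t\to\infty$. Therefore $\mathcal H\ne0$.
\end{proof}

\section{Application to exceptional Lie groups}\label{sec:exc}
The pairs $(\mathfrak g,\mathfrak h)$ of the introduction are symmetric pairs from Berger's list \cite{Ber57}, written using $\so^*(8)\cong\so(6,2)$ and $\mathfrak{su}(2,2)\cong\so(4,2)$. In each case $H$ is closed, and is a finite quotient of $\Spin(\V)\times H_c$ with $H_c$ compact. Let $\mathfrak m$ be the orthogonal complement of $\mathfrak h$ for the Killing form. Its complexification is given by the following table.
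\[\begin{array}{c|cccccc}
\mathfrak g_\C&\mathfrak f_4&\mathfrak e_6&\mathfrak e_7&\mathfrak e_8&\so_{10}&\mathfrak{sl}_{4+l}\\ \hline
\mathfrak m_\C&\mathbf{16}&\mathbf{16}\oplus\mathbf{16}^*&\mathbf{32}\otimes\mathbf 2&\mathbf{128}&\mathbf 8\oplus\mathbf 8&(\mathbf 4\otimes\mathbf l^*)\oplus(\mathbf 4^*\otimes\mathbf l)
\end{array}\]
Every summand is a spin or half-spin representation of $\Spin(\V)$, tensored with a unitary representation of $H_c$.

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
Let $\Gamma=\pi_1(N)$. We may assume that $\mathcal T$ is not empty, so that $\Gamma$ is word hyperbolic with boundary $\mathbb S^{p-1}$. For such a group, the $\hpq$-convex cocompact representations form a union of connected components of $\mathrm{Hom}(\Gamma,\mathrm{PO}(p,q+1))$ \cite{BK23}. So $\mathcal T$ is open and closed in $\mathrm{Hom}(\Gamma,H)$. Its elements are discrete and faithful because their projections are. We must show that the set $G\cdot\mathcal T$ of their conjugates is open and closed in $\mathrm{Hom}(\Gamma,G)$.

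\step{1}{Vanishing}
Let $\phi\in\mathcal T$. By Selberg's lemma, $\phi$ lifts to $\Spin(\V)\times H_c$ on a subgroup of finite index, which we may assume to preserve $M$. Restriction to such a subgroup is injective on cohomology. Since $p\ge3$, Corollary~\ref{cor:vanishing} gives
\begin{equation}\label{eq:H01}
H^0(\Gamma;\mathfrak m)=H^1(\Gamma;\mathfrak m)=0.
\end{equation}

\step{2}{Openness}
Through $\phi$, the group $\Gamma$ acts on $G/H$ and fixes the base point, whose tangent space is $\mathfrak m$. By a theorem of Stowe \cite{Sto80}, a fixed point $y$ of a smooth action of a finitely generated group persists under small deformations when $H^1(\Gamma;\T_y)=0$. So by \eqref{eq:H01}, every representation close to $\phi$ is conjugated into $H$ by an element close to the identity. It then belongs to $G\cdot\mathcal T$.

\step{3}{Closedness}
Choose a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ compatible with $\mathfrak h$. Let $K$ be the corresponding maximal compact subgroup, and $y_0$ the base point of $G/K$. The orbit $Y:=Hy_0$ is totally geodesic.

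Suppose that $g_j^{-1}\phi_jg_j$ converges, with $\phi_j\in\mathcal T$ and $g_j\in G$. Projecting $g_jy_0$ orthogonally to $Y$ gives
\[g_j\in H\exp(Z_j)K,\qquad Z_j\in\mathfrak p\cap\mathfrak m.\]
Since $\mathcal T$ is $H$-invariant and $K$ is compact, we may assume $g_j=\exp(Z_j)$. For each $\gamma\in\Gamma$, the displacement of $\phi_j(\gamma)$ at $g_jy_0$ is bounded. The projection to $Y$ is equivariant and $1$-Lipschitz, so the displacement is bounded at $y_0$ too. By convexity it is bounded on the segment between these two points. In particular, a subsequence of $\phi_j$ converges to some $\phi\in\mathcal T$, and it suffices to prove that $Z_j$ is bounded.

Assume that it is not. Along a subsequence, the segments converge to a ray $\exp(sZ)y_0$, with $Z$ a unit vector of $\mathfrak p\cap\mathfrak m$, and $\phi(\Gamma)$ fixes the endpoint of this ray. Let $b_Z$ be its Busemann function. The restriction of $b_Z$ to $Y$ is convex and critical at $y_0$, so it is minimal there. Each $g\in\phi(\Gamma)$ preserves $Y$ and changes $b_Z$ by a constant. Hence $gy_0$ is a minimum too.

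Write $gy_0=\exp(A)y_0$ with $A\in\mathfrak p\cap\mathfrak h$. Then $b_Z$ is constant on the segment from $y_0$ to $gy_0$. The Hessian of $b_Z$ at $y_0$ is the square root of $(\mathrm{ad}\,Z)^2|_{\mathfrak p}$, so $[A,Z]=0$. Thus $\exp(-A)g$ fixes both $y_0$ and the endpoint of the ray, and it follows that $\mathrm{Ad}(g)Z=Z$. So $Z$ is a non-zero element of $H^0(\Gamma;\mathfrak m)$, which contradicts \eqref{eq:H01}.
\end{proof}

\begin{rem}\label{rem:bend}
Let $\Gamma$ be a torsion-free uniform lattice of $\Spin(p,1)$. The inclusion of $\Spin(p,1)$ in $\Spin(p,q+1)$ gives a point of $\mathcal T$. Suppose that $\hyp^p/\Gamma$ contains an embedded two-sided totally geodesic hypersurface, as suitable arithmetic manifolds do in every dimension. Then bending inside $\Spin(p,2)$ gives non-trivial deformations of this point \cite{JM87}. Hence each triple $(G,H,p)$ of Theorem~\ref{thm:exc} yields non-rigid higher higher Teichm\"uller spaces.
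\end{rem}

\end{document}
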